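\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Anderson localization at Diophantine frequencies for quasiperiodic Schr\"odinger operators with Gevrey potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For one-frequency Schr\"odinger operators with any Gevrey potential of index $s<2$ and any Diophantine frequency, we prove Anderson localization for almost every phase throughout the regime of positive Lyapunov exponents. The same holds at $s=2$ for an explicit full measure set of frequencies, including the golden mean. No transversality, symmetry or largeness of the potential is required. Such a result was previously known for analytic potentials \cite{GJ}. As part of the proof we show that the density of states is absolutely continuous in this regime.
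\end{abstract}

\section{Introduction}

This paper concerns the spectral type of the operators
\begin{equation}\label{op}
H_\theta u(n)=u(n+1)+u(n-1)+v(\theta+n\omega)u(n)
\end{equation}
on $\ell^2(\Z)$. Here $v$ is a real function on $\T=\R/\Z$, the irrational frequency $\omega$ is fixed, and the phase $\theta$ is typical. The transfer matrices at energy $E$ are
\[
A_n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta),\qquad
A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix}.
\]
The Lyapunov exponent and the density of states measure are
\[
L(E)=\inf_n\frac1n\int_\T\ln\|A_n(\theta)\|\,d\theta,\qquad
N(B)=\int_\T\langle\delta_0,1_B(H_\theta)\delta_0\rangle\,d\theta .
\]
Anderson localization on a set of energies means that the spectral measures are pure point on that set, with exponentially decaying eigenfunctions. We call $\omega$ Diophantine if, for some $c>0$ and $\tau\ge1$,
\begin{equation}\label{DC}
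\|k\omega\|:=\dist(k\omega,\Z)\ge c|k|^{-\tau},\qquad k\ne0.
\end{equation}

Positivity of $L$ alone does not give localization. It fails for Liouville frequencies \cite{AS} and, for even $v$, on a dense $G_\delta$ set of phases \cite{JS}. Jitomirskaya \cite{J} proved that for the almost Mathieu operator positivity does suffice for every Diophantine $\omega$ and almost every $\theta$. The expectation that this remains true for rather general potentials goes back to the same paper; see the account in \cite{GJ}.

For analytic $v$ the problem is now solved. Bourgain and Goldstein \cite{BG} obtained localization after removing a null set of frequencies that depends on $v$. For a fixed Diophantine frequency, large coupling was treated in \cite{CSZ,LWYZ}, and the entire regime $L>0$ very recently by Ge and Jitomirskaya \cite{GJ}.

For smooth non-analytic $v$, the fixed frequency results known to us require both large coupling and a condition on the shape of $v$. Cosine-like potentials are covered by \cite{Si,FSW,FV}. Eliasson \cite{El} proved pure point spectrum for Gevrey potentials of index $2$ under two transversality conditions on $v(\theta+x)-v(\theta)$. Klein \cite{Kl} proved localization for Gevrey potentials, nonperturbatively when the index is below $2$, but with frequencies removed. The result of \cite{CGS} for H\"older potentials removes both frequencies and energies. Transversality has recently been dispensed with for monotone potentials \cite{JLS}, which necessarily have a jump.

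Here we solve the fixed frequency problem for Gevrey potentials of index below $2$, and at index $2$ for almost all frequencies. We write $v\in G^s$ if
\[
\sup_\T|v^{(j)}|\le C^{j+1}(j!)^s,\qquad j\ge0.
\]
Let $q_k$ be the continued fraction denominators of $\omega$. At $s=2$ we will use the condition
\begin{equation}\label{R}
\liminf_{j\to\infty}\ \sup_{k\ge j}\ \frac{q_j}{q_k}\ln\frac{q_{k+1}}{q_k}<\infty .
\end{equation}

\begin{theorem}\label{main}
Let $\omega$ be Diophantine and $v\in G^s$. Suppose that $s<2$, or that $s=2$ and \eqref{R} holds. Then
\begin{enumerate}
\item for a.e.\ $\theta$, $H_\theta$ has Anderson localization on $\{E:L(E)>0\}$, and every eigenfunction $u$ with eigenvalue $E$ in this set satisfies
\begin{equation}\label{decay}
\lim_{|n|\to\infty}\frac{\ln(|u(n)|+|u(n+1)|)}{|n|}=-L(E);
\end{equation}
\item the restriction of $N$ to $\{E:L(E)>0\}$ is absolutely continuous.
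\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{R} holds for $\omega$ of bounded type. It also holds for a.e.\ $\omega$. Indeed, by ergodicity of the Gauss map the partial quotients of a.e.\ $\omega$ satisfy $\sup_{i\ge1}a_{j+i}/i^2\le C$ for infinitely many $j$, while $q_j/q_k\le2^{-(k-j-1)/2}$.
\end{remark}

\begin{remark}
The potential may be constant on intervals, and it may have several wells that are exact translates of each other. Both are excluded in \cite{El}. For analytic $v$, \cite{GJ} proves more than Theorem \ref{main}, namely that the exceptional phases have Hausdorff dimension zero.
\end{remark}

Condition \eqref{R} is needed only to show that a null set of energies carries no density of states. Without it we have a statement about every phase.

\begin{theorem}\label{energies}
Let $\omega$ be Diophantine and $v\in G^2$. There is a Lebesgue null set $Z\subset\R$ such that, for every $E\notin Z$ with $L(E)>0$ and every $\theta$, each nonzero polynomially bounded solution of $H_\theta u=Eu$ satisfies \eqref{decay}.
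\end{theorem}

\begin{remark}
We make no claim for $s>2$. Our method needs analytic approximations with error $e^{-cn}$ on strips of width $1/n$, and $G^2$ is the largest Gevrey class that has them. Continuity of the Lyapunov exponent is lost beyond the same index \cite{GWYZ,LTY}.
\end{remark}

\begin{corollary}
Let $v$ and $\omega$ be as in Theorem \ref{main}. Suppose that at each point some derivative $v^{(j)}$, $j\ge1$, is nonzero, and that $\|k\omega\|\ge c|k|^{-1}\ln^{-3}(1+|k|)$ for $k\ne0$. Then for all large $\lambda$ the operator with potential $\lambda v$ has Anderson localization on $\R$ for a.e.\ $\theta$.
\end{corollary}

\begin{proof}
Under these assumptions $L>0$ at all energies for large $\lambda$, by \cite{Kl}.
\end{proof}

Theorem \ref{energies} rests on the absence of double resonances at almost every energy. The difficult case is that of two eigenvalue branches that move with the same velocity as $\theta$ varies. We take from \cite{GJ} the idea of following such a pair until it meets a branch moving the other way, and of playing the reversal of the order of the slopes against the simplicity of eigenvalues. In \cite{GJ} this is implemented with the analytic center of the dual cocycle and the zeros of transfer traces in a fixed strip. We work instead near a Lebesgue density point of the set of resonant energies, in a complex disc of radius comparable to the inverse length of the box. We do not use the results of \cite{GJ}.

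For absolute continuity we rely on a device of Jitomirskaya and Mavi \cite{JM1,JM2}. Once transfer matrices obey a sharp upper bound that is stable under perturbations, approximating $v$ at any positive exponential rate is enough to control them. This is what allows $s=2$.

Section \ref{key} reduces the theorems to three statements, which are proved in Sections \ref{gev}, \ref{typ} and \ref{cross}.

\section{Key lemmas}\label{key}

Throughout, $\omega$ satisfies \eqref{DC}, so $q_{k+1}\le Cq_k^\tau$, and $v\in G^s$ with $1<s\le2$. We write $v_\theta(j)=v(\theta+j\omega)$, and $H^w$ for the operator \eqref{op} with $v_\theta$ replaced by a sequence $w$.

\begin{proposition}\label{ac}
Under the assumptions of Theorem \ref{main}, the singular part of $N$ gives no weight to $\{L>0\}$.
\end{proposition}

For a finite interval $I\subset\Z$ with $|I|$ sites, let $\sigma_1(I,\theta,E)\le\sigma_2(I,\theta,E)\le\cdots$ be the singular values of
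\[
H_\theta-E:\ \ell^2(I)\to\ell^2(\Z).
\]
Thus $\sigma_p\le\eta$ means that $\|(H_\theta-E)u\|\le\eta\|u\|$ on a $p$-dimensional space of vectors supported in $I$. A perturbation of the potential changes each $\sigma_p$ by at most its supremum norm. Vectors whose supports are at distance at least $3$ have orthogonal images, so $p$ such intervals in $I$, each with $\sigma_1\le\eta$, give $\sigma_p(I,\theta,E)\le\eta$.

Call $E$ \emph{regular} if $L(E)>0$ and, for some $M=M(E)$,
\begin{equation}\label{weg}
N([E-\eta,E+\eta])\le M\eta\qquad\text{for all }\eta>0.
\end{equation}
Lebesgue a.e.\ $E$ with $L(E)>0$ is regular.

\begin{lemma}\label{barrier}
Let $E$ be regular and $L=L(E)$. There are $C,c>0$ such that the following holds for every $t>0$, all $n\ge n_0(E,t)$, all $\theta$, and all intervals $I$ with $|I|=n$.
\begin{enumerate}
\item Suppose $\sigma:=\sigma_1(I,\theta,E)\ge e^{-tn}$ and $|w-v_\theta|\le\min(\sigma/2,1/n)$ on $I$. Then for every sequence $u$ and $j\in I$,
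\[
|u(j)|\le e^{Ctn}\Big(e^{-L\dist(j,\Z\setminus I)}\max_{\bar I}|u|+\max_I|(H^w-E)u|\Big),
\]
where $\bar I$ is $I$ together with its two neighbors.
\item There are sites $j,j+1\in I$ such that, whenever $|w-v_\theta|\le n^{-3\tau}$ on $I$, every sequence $u$ satisfies
\[
|u(j)|+|u(j+1)|\le e^{-cn}\max_I|u|+e^{tn}\max_I|(H^w-E)u|.
\]
\end{enumerate}
\end{lemma}

We call the bond $(j,j+1)$ in part 2 a \emph{cut}. To \emph{truncate} $u$ at two cuts is to set it to zero outside the stretch between them. The new terms this creates in $(H^w-E)u$ are, up to sign, the values of $u$ at the four sites of the cuts.

Our main step is the following.

\begin{proposition}\label{double}
For Lebesgue a.e.\ $E$ with $L(E)>0$, every $\epsilon>0$, and all $n\ge n_0(E,\epsilon)$,
\[
\inf_{\theta\in\T}\sigma_2([1,n],\theta,E)>e^{-\epsilon n}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{energies}]
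Let $E$ be regular and satisfy the conclusion of Proposition \ref{double}. Let $u\ne0$ be a polynomially bounded solution, and fix small $\delta,t>0$. Truncating $u$ at cuts in $\pm[\delta n/2,\delta n]$ gives
\[
\sigma_1([-\delta n,\delta n],\theta,E)\le e^{-c\delta n}
\]
for large $n$. By Proposition \ref{double} applied to $[-\delta n,2n]$, the interval $I=[\delta n+3,2n]$ must then have $\sigma_1\ge e^{-tn}$. Lemma \ref{barrier} yields
\[
\limsup_{n\to\infty}n^{-1}\ln|u(n)|\le-(1-\delta)L(E)+Ct.
\]
Let $\delta,t\to0$, and argue in the same way for $n\to-\infty$. The matching lower bound in \eqref{decay} follows from $\|A_n^{-1}\|=\|A_n\|$ and the upper bound \eqref{upper} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part 2 is Proposition \ref{ac}. It implies $N(Z\cap\{L>0\})=0$, so for a.e.\ $\theta$ the spectral measures of $H_\theta$ give no weight to this set. By Schnol's theorem they are carried by the energies that admit a nonzero polynomially bounded solution. Part 1 now follows from Theorem \ref{energies}.
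\end{proof}

\section{Gevrey cocycles}\label{gev}

In this section we prove Proposition \ref{ac}, starting with some general tools.

We have $|\hat v(m)|\le Ce^{-c|m|^{1/s}}$. For small $r>0$ let $v_r$ be the part of the Fourier series with $4\pi r|m|\le c|m|^{1/s}$. It is a real trigonometric polynomial of degree at most $r^{-C}$, and $|v_r'|\le C$ on $|\im z|\le r$. For some $a_0>0$ and all $r'<r$,
\begin{equation}\label{approx}
\|v-v_r\|_{C^1(\T)}+\sup_{|\im z|\le r'}|v_{r'}-v_r|\le\exp(-a_0r^{-1/(s-1)})\le e^{-a_0/r}.
\end{equation}

Fix $E$ and $t>0$. By Furman's theorem \cite{Fu}, $\sup_\theta\|A_k(\theta)\|<e^{k(L(E)+t)}$ for some $k$. This inequality survives small perturbations, and submultiplicativity gives the following form of the bound of \cite{JM1,JM2}. There are $\delta,C_t>0$ such that for every $\theta$ and every complex sequence $w$ with $|w-v_\theta|\le\delta$, the transfer matrices of $H^w$ satisfy
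\begin{equation}\label{upper}
\|A_n^w\|\le C_te^{n(L(E)+t)},\qquad n\ge0.
\end{equation}
For two such sequences, telescoping gives
\begin{equation}\label{tele}
\|A^w_n-A^{w'}_n\|\le C_t^2\,n\,e^{n(L(E)+t)}\sup|w-w'|.
\end{equation}
A small change of energy counts as a change of $w$.

Let $P(k,k')$ be the determinant of $H^w-E$ restricted to $k<j<k'$, with $P(k,k+1)=1$. The entries of transfer matrices are such determinants, up to sign. The Green's function of this restriction satisfies
\begin{equation}\label{cramer}
|G(j,j')|=\frac{|P(k,j)P(j',k')|}{|P(k,k')|},\qquad j\le j'.
\end{equation}

We use two more known facts.

\emph{Cartan's lemma} \cite[Lecture 11]{Le}. If $\mu$ is a finite positive measure with bounded support and mass $|\mu|$, and $0<h<1$, then $\int\ln|z-\zeta|\,d\mu(\zeta)\ge|\mu|\ln(h/e)$ outside discs whose radii sum to at most $5h$.

\emph{The avalanche principle} of \cite{GS1}, in the form of \cite[Section 2.4]{DK}. Let $\Lambda$ exceed an absolute constant. If $g_1,\dots,g_m\in SL_2(\mathbb C)$ satisfy $\|g_j\|\ge\Lambda$ and $\|g_{j+1}g_j\|\ge\Lambda^{-1/2}\|g_{j+1}\|\|g_j\|$, then
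\[
\Big|\ln\|g_m\cdots g_1\|+\sum_{j=2}^{m-1}\ln\|g_j\|-\sum_{j=1}^{m-1}\ln\|g_{j+1}g_j\|\Big|\le Cm/\Lambda .
\]

Put $\beta=1/(2\tau)$.

\begin{lemma}\label{ldt}
Under the assumptions of Theorem \ref{main}, let $L(E)>0$. There is $\eta_0>0$ such that for large $n$ and all $\theta$ outside a set of measure $e^{-n^\beta}$, some interval $I=[j_1,j_2]\subset(-n,n)$ containing $0$ has the following property. At every energy $E+i\eta$ with $0\le\eta\le\eta_0$, the Green's function of $H_\theta$ on $I$ satisfies
\[
|G_I(0,j_1)|+|G_I(0,j_2)|\le e^{-n^\beta},\qquad |G_I(0,0)|\le e^n.
\]
\end{lemma}

\begin{proof}
We show that the acceleration, in the sense of \cite{Av}, stays bounded along a sequence of approximations to $v$.

Let $L=L(E)$. Given a denominator $Q_0$, let $Q_{k+1}$ be the first denominator that is at least $100Q_k$. For some $K$ and arbitrarily large $Q_0$,
\begin{equation}\label{K}
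Q_0^{s-1}Q_k^{-1}\ln(Q_{k+1}/Q_k)\le K,\qquad k\ge0.
\end{equation}
For $s<2$ this follows from \eqref{DC}. For $s=2$ it follows from \eqref{R}, since the denominator preceding $Q_{k+1}$ lies in $[Q_k,100Q_k)$.

We choose $t>0$ small, then $t_0$ small compared with $t/(1+K)$, and then $Q_0$ large. The constants $C$ in this proof are independent of these choices. Set
\[
h_k=20/Q_k,\qquad r_k=100Q_k^{1-s}\ge5h_k.
\]
Let $n_0=Q_0$, and let $n_{k+1}$ be the least multiple of $n_k$ that is at least $Q_{k+1}$. Then $Q_k\le n_k\le2Q_k$. Let $A_n^k$ be the transfer matrices of $v_{r_k}$, and put
\[
L^k_n(y)=\frac1n\int_\T\ln\|A^k_n(x+iy)\|\,dx.
\]
This function is convex and even. On $|\im z|\le r_k$ we have \eqref{upper} with $t_0$, so $\frac1n\ln\|A^k_n\|\le L+2t_0$ there for $n\ge Q_0$. The error in \eqref{approx} for $r=r_k$ is $e^{-a_1Q_k}$, with $a_1>0$ fixed. We take $t$ small compared with $a_1$ and $L$.

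\emph{Good lines.} Let $n=n_k$. Suppose that $L^k_{3n}(0)\ge L-\epsilon$, where $\epsilon\ge t_0$, and that the right derivative of $L^k_{3n}$ at $h_k$ is at most $\kappa$. Given $0<h\le h_k/2$, put $\epsilon'=\epsilon+\kappa h_k\ln(h_k/h)$. We claim that
\begin{equation}\label{good}
\|A^k_{2n}(x+iy)\|\ge e^{2n(L-C\epsilon')}
\end{equation}
holds in each of two cases:
\begin{enumerate}
\item[(a)] for all $x$, if $|y|\le h_k/4$ and $y$ avoids a set of measure $h$;
\item[(b)] for $y=0$, if $x$ avoids a set of measure $Q_kh$.
\end{enumerate}

The subharmonic function $u=\frac1{3n}\ln\|A^k_{3n}\|$ has Riesz mass at most $\kappa$ per period in $|y|<h_k$. By Chebyshev's inequality there is a real $x_0$ with $u(x_0)\ge L-C\epsilon$ and with mass at most $C\kappa h_k$ in the disc $D(x_0,h_k)$. On this disc, write $u$ as its least harmonic majorant plus a Green potential. Harnack's inequality for the first term and Cartan's lemma for the second give $u\ge L-C\epsilon'$ on $D(x_0,h_k/2)$, outside discs of total diameter $h$.

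Every $z$ with $|\im z|\le h_k/4$ equals $z'+j\omega$ modulo $1$, with $0\le j<Q_k$ and $z'\in D(x_0,h_k/2)$. By \eqref{upper},
\[
\|A^k_{3n}(z')\|\le e^{n(L+2t_0)}\|A^k_{2n}(z)\|.
\]
Projecting the exceptional discs onto the two axes proves the claim.

If $\epsilon'\le t$, then on a line as in (a) the avalanche principle applies to the matrices $A^k_n(z+jn\omega)$. Integrating in $x$, we get
\begin{equation}\label{ap}
L^k_{mn}(y)=\frac{2(m-1)}mL^k_{2n}(y)-\frac{m-2}mL^k_n(y)+O(e^{-cn})
\end{equation}
uniformly in $m\ge1$.

\emph{The first scale.} Let $n=3n_0$. The function $\frac1n\ln\|A_n\|$ has mean at least $L$ and is at most $L+2t_0$. So it exceeds $L-a_1/10$ outside a set of measure $Ct_0$, and \eqref{tele} gives $L^0_n(0)\ge L-Ct_0$. By convexity and the upper bound at $r_0$, the slope of $L^0_n$ at $h_0$ is at most $Ct_0/r_0$.

Now (a) with $h=h_0/10$ and \eqref{ap} give a $y\in[0,h_0/4]$ such that $L^0_l(y)\ge L-Ct_0$ for every multiple $l$ of $n_0$. Using convexity again, for all these $l$,
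\[
(L^0_l)'(h_0)\le\kappa_0:=Ct_0/r_0,\qquad L^0_l(0)\ge L-Ct_0.
\]

\emph{Induction.} We show that for every $k$ and every multiple $l$ of $n_k$,
\begin{equation}\label{ind}
(L^k_l)'(h_k)\le2\kappa_0,\qquad L^k_l(0)\ge L-C't_0,
\end{equation}
where $C'$ is a fixed constant. Assume this up to level $k$, and use (a) with $h=h_{k+1}/2$. By \eqref{K}, $\epsilon'\le Ct_0(1+K)\le t$. We obtain good heights
\[
y_1\in[h_{k+1},2h_{k+1}],\qquad y_2\in[3h_{k+1},4h_{k+1}].
\]
By \eqref{approx} and \eqref{tele}, on these two lines the norms of $A^{k+1}_l$ and $A^k_l$ have ratio $1+O(e^{-a_1Q_k/2})$ for $l=n_k,2n_k$. Hence \eqref{ap}, with $n=n_k$, holds for both cocycles. Therefore
\[
|L^{k+1}_l(y_i)-L^k_l(y_i)|\le e^{-cQ_k},\qquad i=1,2,
\]
for all multiples $l$ of $n_k$. Comparing the chords over $[y_1,y_2]$ gives
\begin{align*}
(L^{k+1}_l)'(y_1)&\le(L^k_l)'(h_k)+Q_{k+1}e^{-cQ_k},\\
L^{k+1}_l(0)&\ge L^k_l(0)-e^{-cQ_k}-2h_{k+1}(L^{k+1}_l)'(y_1).
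\end{align*}
For large $Q_0$, the increments in the first line sum to less than $\kappa_0$, by \eqref{DC}. The losses in the second line then sum to at most $Ct_0$. This proves \eqref{ind}.

\emph{Conclusion.} For large $k$ use (b) with $h=h_k\exp(-tQ_k/(40\kappa_0))$, and then \eqref{tele}. We get $\|A_{2n_k}(\theta-n_k\omega)\|\ge e^{2n_k(L-Ct)}$ outside a set of $\theta$ of measure $e^{-cn_k}$. One entry of this matrix is then a determinant of comparable size, on an interval $I$ with endpoints $\pm n_k+O(1)$. Since the determinant has real zeros, its modulus increases when $E$ is replaced by $E+i\eta$. By \eqref{upper} and \eqref{cramer},
\[
|G_I(0,j_1)|+|G_I(0,j_2)|\le e^{-Ln_k/2},\qquad |G_I(0,0)|\le e^{Ctn_k}.
\]
Given $n$, take the largest $k$ with $n_k<n-2$. Then $n_k\ge cn^{1/\tau}$, and the lemma follows.
\end{proof}

The next lemma is the usual repulsion of levels in one dimension.

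\begin{lemma}\label{wron}
Let $H$ be a Schr\"odinger operator on a finite interval containing $[-p,p]$, $p\ge1$. Let $S$ be a two-dimensional real subspace of the spectral subspace of an interval of length $\Delta\le1$. Then $S$ contains a unit vector whose norm on $[-p,p]$ is at most $e^{Cp}\sqrt\Delta$. Here $C$ depends only on a bound for the potential.
\end{lemma}

\begin{proof}
For a suitable $\lambda$ we have $\|(H-\lambda)u\|\le\Delta\|u\|$ on $S$. By Green's identity an orthonormal basis $u,u'$ of $S$ satisfies $|u(0)u'(1)-u(1)u'(0)|\le2\Delta$. So some unit vector of $S$ has norm at most $\sqrt{2\Delta}$ on $\{0,1\}$. Now iterate the difference equation.
\end{proof}

We next discard the energies at which finite volume eigenvalue branches are nearly flat or turn sharply, in the spirit of \cite{GS2}. Let $H^{(n)}_\theta$ be the restriction to $[-n,n]$ of \eqref{op} with $v$ replaced by $v_{a_0/n}$. By \eqref{approx} this changes $v$ by at most $e^{-n}$ in $C^1$. The eigenvalues $\lambda_j(\theta)$ are simple. They and the real unit eigenvectors $\psi_j(\theta)$ are analytic on $\T$. Put
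\[
\rho_n=\exp(-n^{\beta/2}).
\]

\begin{lemma}\label{sard}
For large $n$ there is a union $X_n$ of at most $n^C$ intervals of length $3\rho_n$ such that, if $E\notin X_n$ and $|\lambda_j(\theta)-E|\le\rho_n$, then at $\theta$
\begin{equation}\label{reg}
|\lambda_j'|\ge\rho_n^2,\qquad |\lambda_j''|,\ \|\psi_j'\|\le\rho_n^{-2},\qquad
|\lambda_i'-\lambda_j'|\le\rho_n^{-2}|\lambda_i-\lambda_j|\ \text{ for all }i.
\end{equation}
Moreover, $\lambda_j^{-1}([E-\rho_n,E+\rho_n])$ consists of at most $n^C$ arcs, each mapped diffeomorphically onto that interval.
\end{lemma}

\begin{proof}
Consider the functions
\[
\lambda_j,\quad \lambda_j',\quad \lambda_j'',\quad \psi_j(m)^2,\quad \|\psi_j'\|^2,\quad \lambda_i-\lambda_j,\quad \frac{\lambda_i'-\lambda_j'}{\lambda_i-\lambda_j}\qquad(i\ne j).
\]
By implicit differentiation and Cramer's rule for the eigenprojection, each is a rational expression of degree at most $n^C$ in $e^{2\pi i\theta},\lambda_i,\lambda_j$. The denominators do not vanish for real $\theta$. By B\'ezout's bound on isolated solutions, each function is constant or takes every value at most $n^C$ times.

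Lemma \ref{wron} gives $|\lambda_i-\lambda_j|\ge e^{-Cn}$. Hence $\lambda_j'$, $\psi_j(m)$ and $\ln|\lambda_i-\lambda_j|$ have total variation at most $n^C$.

The set where \eqref{reg} fails is a union of at most $n^C$ arcs. On each of them either $|\lambda_j'|<\rho_n^2$ or, by Chebyshev's inequality, the length is at most $n^C\rho_n^2$. So their images under $\lambda_j$ have length at most $\rho_n$. Let $X_n$ cover the closed $\rho_n$-neighborhoods of all these images. The last assertion follows from \eqref{reg} and the bound on the number of preimages.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ac}]
Let $m(z)$ be the Borel transform of $N$. Let $m_n(z)$ be that of
\[
N_n=\sum_j\int_\T\psi_j(\theta;0)^2\,\delta_{\lambda_j(\theta)}\,d\theta.
\]
Let $L(E)>0$, and take $\theta$ and $I$ as in Lemma \ref{ldt}. By the resolvent identity, the $(0,0)$ entries of the Green's functions of $H_\theta$ on $\Z$ and on $[-n,n]$, at $E+i\eta$, are both within $e^{-n^\beta}/\eta$ of $G_I(0,0)$. Integrating in $\theta$, we find that at $E+i\eta$
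\begin{equation}\label{borel}
|m|\le e^n+Ce^{-n^\beta}/\eta,\qquad |m-m_n|\le Ce^{-n^\beta}/\eta+e^{-n}/\eta^2.
\end{equation}

The first bound, used with $\eta=e^{-2n}$, implies
\[
N([E-\eta,E+\eta])\le\exp\big(-(\ln1/\eta)^{\beta/2}\big)\qquad\text{for }\eta<\eta(E).
\]
An interval of $X_n$ that meets $\{E:\eta(E)>1/l\}$ therefore has $N$-measure at most $\exp(-cn^{\beta^2/4})$ for large $n$. By the Borel--Cantelli lemma, $N$-a.e.\ $E$ with $L(E)>0$ lies in only finitely many $X_n$.

Fix such an $E$. By Lemma \ref{sard}, on $[E-\rho_n,E+\rho_n]$ the measure $N_n$ has a density $g_n$ with $|g_n|+|g_n'|\le\rho_n^{-9}$. Put $\eta_n=\exp(-n^\beta/2)$. For $\eta\in\{\eta_{n-1},\eta_n\}$ and large $n$ we get
\[
|\im m_n(E+i\eta)-\pi g_n(E)|\le\eta^{1/2}.
\]
Together with the second bound in \eqref{borel}, this shows that the increments of $\im m(E+i\eta_n)$ are summable. But the singular part of $N$ is carried by the set where $\im m(E+i\eta)\to\infty$ as $\eta\to0$.
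\end{proof}

\section{Regular energies}\label{typ}

Here we prove Lemma \ref{barrier} and attach a finite set of velocities to almost every regular energy.

Fix $E$, and let $d(I,\theta,\eta)$ be the number of $p$ with $\sigma_p(I,\theta,E)\le\eta$. If $B\subset\T$ is a Borel set whose translates $B+k\omega$, $0\le k\le|I|+1$, are disjoint, then
\begin{equation}\label{count}
\int_Bd(I,\theta,\eta)\,d\theta\le N([E-\eta,E+\eta]).
\end{equation}
Indeed, each visit $x+m\omega\in B$ provides a space of dimension $d(I,x+m\omega,\eta)$, supported in $I+m$, on which $\|(H_x-E)u\|\le\eta\|u\|$. These supports are at distance at least $3$ from each other. By the min-max principle, the restriction of $H_x$ to a long interval has at least as many eigenvalues in $[E-\eta,E+\eta]$ as the total dimension of the spaces inside it. The ergodic theorem gives \eqref{count}.

Let $E$ be regular. Take $B=[\theta-\eta,\theta+\eta]$ and use \eqref{count} with $C\eta$ in place of $\eta$. We obtain an integer $M_1=M_1(E)$ such that
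\begin{equation}\label{bounded}
d(I,\theta,\eta)\le M_1\quad\text{if }\|k\omega\|>2\eta\text{ for }0<k\le|I|+1.
\end{equation}

\begin{proof}[Proof of Lemma \ref{barrier}]
Divide $I$ into blocks of length about $c\eta^{-1/\tau}$, deleting two sites between consecutive blocks. Each deleted site changes the count by at most one, so \eqref{bounded} gives $d(I,\theta,\eta)\le C(1+n\eta^{1/\tau})$. Thus the numbers $\sigma_p=\sigma_p(I,\theta,E)$ satisfy
\begin{equation}\label{sigmap}
\sigma_p\ge c(p/n)^\tau\qquad\text{for }p\ge C.
\end{equation}

Let $D(w)$ be the product of the singular values of $H^w-E$ on $\ell^2(I)$. This map has $n+2$ nonzero rows, and the minor obtained by deleting rows $k<k'$ is $\pm P(k,k')$. By the Cauchy--Binet formula,
\[
D(w)^2=\sum_{k<k'\text{ in }\bar I}|P(k,k')|^2.
\]
In particular $D(w)$ is at least the norm of the transfer matrix across $I$. Since $\frac1n\ln\|A_n\|\to L$ in measure, there is a phase $\theta'=\theta+o(1)$ with $D(v_{\theta'})\ge e^{n(L-t)}$. Here $o(1)$ is uniform in $\theta$.

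Under the hypotheses of part 1, the singular values for $w$ are at least $\sigma_p/2$. They differ from those for $v_{\theta'}$ by at most some $\delta=o(1)$. By \eqref{sigmap},
\[
\frac{D(v_{\theta'})}{D(w)}\le\prod_p\Big(1+\frac{2\delta}{\sigma_p}\Big)
\le e^{Ctn}\exp\Big(n\int_0^1\ln(1+C\delta x^{-\tau})\,dx\Big)\le e^{C'tn}.
\]
So $|P(k,k')|\ge e^{n(L-Ct)}$ for some $k<k'$. By \eqref{upper}, $k$ and $k'$ are within $Ctn$ of the ends of $I$. For $k<j<k'$, part 1 follows from the Poisson formula, \eqref{upper} and \eqref{cramer}. For the remaining $j$ it is trivial.

For part 2, choose $M_1+1$ intervals of length at least $cn$ in the interior of $I$, at distance at least $3$ from each other. By \eqref{bounded}, one of them has $\sigma_1>n^{-2\tau}$. Apply part 1 at its two middle sites, with a sufficiently small value of $t$.
\end{proof}

Call $E$ \emph{typical} if it is regular and lies in only finitely many $X_n$. Lebesgue a.e.\ $E$ with $L(E)>0$ is typical.

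An \emph{$(n,\eta)$-state} at $(\theta,E)$ is a real unit vector $\phi$, supported in an interval with at most $n$ sites, such that $\|(H_\theta-E)\phi\|\le\eta$. Its \emph{velocity} is $\langle\phi,H_\theta'\phi\rangle$, where $H_\theta'=\partial_\theta H_\theta$. Translating $\phi$ gives a state at a translated phase, with the same velocity.

\begin{lemma}\label{agree}
Let $E$ be typical, $0<\epsilon<1$, and $n$ large. Let $\phi$ be a real unit vector supported in $[-n,n]$ with $\|(H_\theta-E)\phi\|\le e^{-\epsilon n}$. Consider the eigenvectors $\psi_j(\theta)$ of $H^{(n)}_\theta$ with $|\lambda_j(\theta)-E|\le e^{-\epsilon n/2}$. Then $\phi$ is within $2e^{-\epsilon n/2}$ of their span, and its velocity is within $e^{-\epsilon n/4}$ of each corresponding $\lambda_j'(\theta)$.
\end{lemma}

\begin{proof}
The first assertion is the spectral theorem. The matrix of $\partial_\theta H^{(n)}_\theta$ on the span has diagonal entries $\lambda_i'$ and off-diagonal entries $(\lambda_k-\lambda_i)\langle\psi_i,\psi_k'\rangle$. By \eqref{reg} it is within $Cn\rho_n^{-2}e^{-\epsilon n/2}$ of $\lambda_j'$ times the identity.
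\end{proof}

The next statement replaces the limiting currents of \cite{GJ}.

\begin{proposition}\label{vel}
For typical $E$ there is a finite set $V(E)\subset\R\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item For every $\epsilon>0$ there is $\epsilon'>0$ such that, for large $n$, the velocity of every $(n,e^{-\epsilon n})$-state at energy $E$ is within $e^{-\epsilon'n}$ of $V(E)$.
\item For some $c_1>0$, each point of $V(E)$ is the limit as $n\to\infty$ of velocities of $(n,e^{-c_1n})$-states at energy $E$.
\item If $V(E)$ is nonempty, it contains numbers of both signs.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V_n$ be the compact set of velocities of all $(n,e^{-c_1n})$-states at energy $E$, where $c_1=c_1(E)$ is small.

Let $\phi$ be an $(n,e^{-\epsilon n})$-state at $(\theta,E)$, supported in $[1,n]$, with $\epsilon<1$. By Lemma \ref{agree}, $H^{(10n)}_\theta$ has an eigenvalue with $|\lambda_j(\theta)-E|\le e^{-\epsilon n/2}$ whose eigenvector satisfies $|\psi_j(\theta;m)|\ge n^{-2}$ at some $m\in[1,n]$. By \eqref{reg} we can move to a phase $\theta'$ with $\lambda_j(\theta')=E$, changing $\lambda_j'$ and $\psi_j$ by at most $e^{-\epsilon n/3}$.

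Truncate $\psi_j(\theta')$ at cuts in the two intervals of length $n/4$ adjacent to $m$, and normalize. If $c_1$ is small enough, independently of $\epsilon$, the velocity of the resulting state lies in $V_{n-1}\cap V_n\cap V_{n+1}$. By Lemma \ref{agree}, used at $\theta$ and at $\theta'$, it is exponentially close to the velocity of $\phi$.

Taking $\epsilon=c_1$, we see that either $V_n$ is eventually empty, and we put $V(E)=\emptyset$, or $V_n$ converges exponentially fast in the Hausdorff metric to a compact set $V(E)$. Parts 1 and 2 follow. Every point of $V(E)$ is exponentially close to a number $\lambda_j'$ with $|\lambda_j'|\ge\rho_{10n}^2$, so it is nonzero.

To see that $V(E)$ is finite, put $\eta=e^{-c_1n}$ and take $p$ distinct points of $V(E)$. Represent them by $(n,\eta)$-states supported in $[1,n]$, at phases $\theta_1,\dots,\theta_p$. For large $n$ the arcs
\[
[\theta_i-\eta,\theta_i+\eta]+k\omega,\qquad 1\le i\le p,\quad 0\le k\le n+1,
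\]
are disjoint. For equal $i$ this follows from \eqref{DC}. For different $i$, an overlap would give two states in $[-3n,3n]$ at the same phase, with errors $C\eta$, and their velocities would be exponentially close by Lemma \ref{agree}. Now \eqref{count} and \eqref{weg} give $p\le CM$.

Suppose finally that $V(E)$ is nonempty and $a=\min V(E)>0$. The case of negative velocities is the same. Fix a large $n$. Let $\psi$ be a unit eigenvector of $H_\theta$ restricted to a long interval $[1,l]$, with eigenvalue $\lambda$ and $|\lambda-E|\le e^{-n}$. Choose one cut in each of the consecutive blocks of $n$ sites. This splits $\psi$ into pieces $\phi_i$ with at most $2n$ sites. Omitting the two end pieces,
\[
\sum_i\|(H_\theta-E)\phi_i\|^2\le e^{-cn}.
\]
Apart from pieces of total squared norm at most $e^{-cn/2}$, these are multiples of $(2n,e^{-cn/4})$-states, whose velocities exceed $a/2$. Since $H_\theta'$ is diagonal,
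\[
\lambda'(\theta)=\langle\psi,H_\theta'\psi\rangle\ge\frac a4-C\sum_{\dist(j,\{1,l\})\le3n}\psi(j)^2.
\]

Let $0\le f\le1$ be continuous and supported within $e^{-n}$ of $E$, with $f(E)=1$. Multiply by $f(\lambda)$, sum over the eigenvalues, and integrate over $\T$. Each $f(\lambda)\lambda'$ has integral zero, so
\[
\frac a4\int_\T\operatorname{tr}f\big(H_\theta|_{[1,l]}\big)\,d\theta\le Cn.
\]
Letting $l\to\infty$ gives $\int f\,dN=0$. But $V(E)\ne\emptyset$ implies that $E$ is in the spectrum, which is the support of $N$. This is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{double}}\label{cross}

We first record a familiar property of polynomials with real roots. Let $F(x,y)$ be monic in $y$ with coefficients holomorphic in $x$, and let $g$ be holomorphic. Then, for either sign,
\begin{equation}\label{sub}
x\mapsto\max\{\pm\im(y-g(x)):F(x,y)=0\}\quad\text{is subharmonic.}
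\end{equation}
Indeed, this function is continuous, and off a discrete set it is locally a maximum of harmonic functions.

\begin{lemma}\label{hyp}
Suppose that on a fixed disc centered on $\R$ all roots of $F(x,\cdot)$ are within $\delta$ of $g(x)$, and that both the roots and $g(x)$ are real for real $x$. Then on the concentric disc of half the radius, all roots satisfy $|\im(y-g(x))|\le C\delta|\im x|$. In particular, simple real roots satisfy $|y'-g'|\le C\delta$ there.
\end{lemma}

\begin{proof}
The functions \eqref{sub} vanish on the real diameter and are at most $\delta$. Compare them, in each half disc, with the harmonic measure of the semicircle.
\end{proof}

Suppose Proposition \ref{double} fails. Then there are $\epsilon\in(0,1)$ and a positive measure set of typical $E$ such that
\begin{equation}\label{res}
\inf_\theta\sigma_2([1,n],\theta,E)\le e^{-\epsilon n}
\end{equation}
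for infinitely many $n$. By the theorems of Egorov and Lusin, this set contains a compact set $\K$ of positive measure on which:
\begin{itemize}
\item $L$ is bounded away from zero, and $M$, $M_1$ can be taken constant;
\item the constants and thresholds in Lemma \ref{barrier} and Proposition \ref{vel}(1) are uniform, for each fixed value of the parameters $t$ and $\epsilon$ there;
\item $V(E)$ is continuous and has constant cardinality.
\end{itemize}

Let $E_0\in\K$ be a density point of $\K$. We let $n\to\infty$ through values for which \eqref{res} holds at $E_0$, passing to subsequences freely. We also fix a large even integer $R$, which is specified in Steps 5 and 6. The constants $c,C$ that appear in exponents do not depend on $R$.

\medskip\noindent\textbf{Step 1: two curves.}
Let $\delta=\rho_{2n^2}^{10}$ and $J=[E_0-\delta,E_0+\delta]$. We construct $a,b\in V(E_0)$ with $ab<0$, and smooth functions $\theta_\pm$ on $J$, such that for all $E\in J$
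\begin{align}
\sigma_2([-2n,2n],\theta_+(E),E)&\le e^{-cn},& \theta_+'(E)&=1/a+o(1),\label{plus}\\
\sigma_1([-2n^2,2n^2],\theta_-(E),E)&\le e^{-cn^2},& \theta_-'(E)&=1/b+o(1).\label{minus}
\end{align}

By \eqref{res} there are a phase $\theta_0$ and a two-dimensional space $S$ of vectors supported in $[1,n]$ whose unit vectors are $(n,e^{-\epsilon n})$-states. By Lemma \ref{agree}, $S$ is exponentially close to a subspace of the span of the eigenvectors of $H^{(2n)}_{\theta_0}$ with $|\lambda_i-E_0|\le e^{-\epsilon n/2}$. Choose one of these eigenvalues, $\lambda_j$, and let $\theta_+$ be its local inverse on $J$. By Lemma \ref{agree}, Proposition \ref{vel} and \eqref{reg}, $\lambda_j'=a+o(1)$ on $\theta_+(J)$ for some $a\in V(E_0)$.

The arc $\theta_+(J)$ has length at most $2\delta\rho_{2n}^{-2}$. By \eqref{reg}, along this arc the differences $\lambda_i-\lambda_j$ change by factors $1+o(1)$, and the eigenvectors $\psi_i$ in question move by less than any power of $1/n$. Keeping the coefficients in the basis $\psi_i$ fixed, we get for each $E\in J$ a space within $o(1)$ of $S$ on which $H^{(2n)}_{\theta_+(E)}-E$ has norm $O(e^{-\epsilon n/2})$. Truncate it at cuts for $(\theta_0,E_0)$ in $\pm[n+1,2n]$. This gives \eqref{plus}.

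By Proposition \ref{vel}(3) there is $b\in V(E_0)$ with $ab<0$. The same construction, starting from one $(n^2,e^{-c_1n^2})$-state with velocity $b+o(1)$, gives \eqref{minus}. We assume $a>0>b$. In the other case, reverse the sign of the variable $x$ introduced in Step 4.

\medskip\noindent\textbf{Step 2: a crossing where $\K$ is dense.}
Choose a denominator $q$ with $\delta^{-3\tau}\le q\le C\delta^{-3\tau^2}$. Then $q$ grows faster than any power of $n$, while $\ln q=O(\sqrt n)$. Recall that $\|k\omega\|\ge1/(2q)$ for $0<k<q$. Put
\[
m=\lfloor q/(3R^{M_1+1})\rfloor.
\]

The function $\theta_--\theta_+$ is bi-Lipschitz, and it maps the middle half of $J$ onto an arc of length at least $c\delta$. For any denominator $q'$, each block of $q'$ consecutive multiples of $\omega$ has at least $c\delta q'-2$ points in this arc. Take $q'$ between $C/\delta$ and $C'\delta^{-\tau}$. We find at least $c\delta m$ energies $E$ in the middle half of $J$ such that
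\[
\theta_-(E)-\theta_+(E)=k\omega\pmod 1\qquad\text{for some }1\le k\le m/2.
\]
These energies are $c/q$-separated. Since $|J\setminus\K|=o(\delta)$ and $m/q$ is bounded below, one of them, $E_1$, satisfies
\begin{equation}\label{dens}
\big|[E_1-c/q,E_1+c/q]\setminus\K\big|=o(1/q).
\end{equation}

Choose $E_*\in\K$ with $E_*-E_1=o(1/q)$, and put $\theta_*=\theta_+(E_*)$. Replace $\theta_-$ by $\theta_--k\omega$, where $k$ corresponds to $E_1$. Then $\theta_-(E_*)=\theta_*+o(1/q)$, and \eqref{minus} holds with the interval $[-m,m]$.

\medskip\noindent\textbf{Step 3: a box without edge states.}
By \eqref{bounded} at $E_*$, we have $d([-q/3,q/3],\theta_*,1/(5q))\le M_1$. Hence there is $\ell=R^im$, $0\le i\le M_1$, such that both intervals $I_\pm=\pm[\ell+3,R\ell]$ satisfy
\begin{equation}\label{zone}
\sigma_1(I_\pm,\theta_*,E_*)>1/(5q).
\end{equation}

Let $O=\{R\ell/2<|j|\le R\ell\}$. The restriction of $H_{\theta_*}$ to either component of $O$ has at most two eigenvalues within $1/(5q)$ of $E_*$. Otherwise a combination of eigenvectors would vanish at both end sites and contradict \eqref{zone}. So we can choose $h\in[0,1/(20q)]$ with
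\begin{equation}\label{outer}
\dist\big(E_*,\operatorname{spec}(H_{\theta_*}|_O)+h\big)\ge1/(500q).
\end{equation}
Let $\tilde H_\theta$ be the operator on $[-R\ell,R\ell]$ with potential
\[
v_{a_0/q}(\theta+j\omega)+h1_O(j).
\]
It is holomorphic in $\theta$, with bounded derivative for $|\im\theta|\le a_0/q$. By \eqref{approx}, $\|v-v_{a_0/q}\|_{C^1}\le e^{-q}$. It is here that $s\le2$ is essential.

Let $c_0$ be a small constant. Let $\theta$ be real with $|\theta-\theta_*|\le c_0/q$, and let $\psi$ be a unit eigenvector of $\tilde H_\theta$ whose eigenvalue satisfies $|\lambda-E_*|\le c_0/q$. Lemma \ref{barrier}(1) applies on $I_\pm$ and gives
\[
|\psi(j)|\le e^{-L(E_*)(|j|-\ell)+o(\ell)},\qquad 2\ell\le|j|\le R\ell/2.
\]
By \eqref{outer} and the Poisson formula, the norm of $\psi$ on $O$ is then at most $e^{-cR\ell}$.

This has two consequences. First, $\psi$ is within $e^{-cR\ell}$ of an $(R\ell+1,e^{-cR\ell})$-state at $(\theta,\lambda)$. By Proposition \ref{vel}(1),
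\begin{equation}\label{speed}
\dist\big(\lambda'(\theta),V(\lambda)\big)\le e^{-cR\ell}\qquad\text{if }\lambda=\lambda(\theta)\in\K.
\end{equation}
Second, the norm of $\psi$ outside $[-2\ell,2\ell]$ is $o(1)$. By Lemma \ref{wron}, any two such eigenvalues differ by at least
\begin{equation}\label{gap}
\Gamma:=e^{-C\ell}.
\end{equation}
The rest of the proof exploits the fact that \eqref{speed} improves with $R$ while \eqref{gap} does not deteriorate.

\medskip\noindent\textbf{Step 4: rescaling.}
By \eqref{bounded}, $\tilde H_{\theta_*}$ has at most $M_1+2$ eigenvalues within $c_0/q$ of $E_*$. Along a subsequence, exactly $d$ of them equal $E_*+o(1/q)$, and the rest of the spectrum stays at distance at least $\gamma_0/q$ from $E_*$, for some $\gamma_0>0$. By \eqref{plus}, $d\ge2$.

Fix a sufficiently small $\gamma>0$ and put
\[
r=\gamma/q,\qquad x=(\theta-\theta_*)/r,\qquad y=(E-E_*)/r.
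\]
For complex $|x|<4$ these $d$ eigenvalues remain separated from the others. In the new variables they are the roots of a polynomial $W(x,y)$, monic of degree $d$ in $y$, with coefficients holomorphic in $x$. All roots satisfy $|y|\le C|x|+o(1)$. For real $x$ they are real and uniformly Lipschitz, and we label them
\[
y_1(x)<\dots<y_d(x).
\]
Their gaps are at least $\Gamma$. Let $\K'$ be $\K$ in the variable $y$. By \eqref{dens}, it covers the range of the $y_i$ up to measure $o(1)$.

Along a subsequence $W$ converges locally uniformly. We claim that
\begin{equation}\label{lines}
W(x,y)\to\prod_{i=1}^d(y-\alpha_ix),\qquad \alpha_i\in V(E_0).
\end{equation}
Take a small disc centered on $\R$ on which the distinct roots of the limit are holomorphic and stay apart. Let $g$ be one of them. Lemma \ref{hyp}, applied to the factor of $W$ whose roots tend to $g$, shows that the corresponding $y_i$ tend to $g$ in $C^1$ on an interval.

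Suppose $g$ is constant. This constant is then a root of the limit for all $x$, including $x=0$, so $g=0$. Thus there are $(R\ell+1,o(r))$-states at energy $E_*$ for all phases in an arc of length $cr$. This contradicts \eqref{count} and \eqref{weg}.

So $g'\ne0$ on a subinterval. There $y_i(x)\in\K'$ outside a set of measure $o(1)$. By \eqref{speed} and the continuity of $V$, $g'$ takes values in the finite set $V(E_0)$. Hence $g$ is affine and extends to a root for all $x$, so $g(0)=0$. This proves \eqref{lines}.

Lemma \ref{hyp} now shows that the $y_i$ converge in $C^1$ on compact subsets of $(-4,4)\setminus\{0\}$.

\medskip\noindent\textbf{Step 5: branches with equal slopes are translates.}
Let $\alpha$ be a slope in \eqref{lines}, of multiplicity $p$. For $y$ in the annulus $1/3<|y/\alpha|<3$, the function $W(\cdot,y)$ has exactly $p$ zeros $x_1(y),\dots,x_p(y)$ near $y/\alpha$. Let $\bar x(y)$ be their mean. The sums
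\[
S_k(y)=\sum_{i=1}^p\big(x_i(y)-\bar x(y)\big)^k,\qquad k\le p,
\]
are bounded and holomorphic on the annulus.

For real $y$ the $x_i$ are the inverse functions of $p$ of the real branches. So they are real and $c\Gamma$-separated. If moreover $y\in\K'$, then by \eqref{speed} the slopes of these branches are all within $e^{-cR\ell}$ of the unique point of $V(E_*+ry)$ near $\alpha$. Hence $|S_k'(y)|\le e^{-cR\ell}$ on a subset of the segment $1\le y/\alpha\le2$ of relative measure $1-o(1)$.

By the two-constants theorem the same bound, with a smaller $c$, holds for $1/2\le|y/\alpha|\le5/2$. So the $S_k$ are constant there up to $e^{-cR\ell}$. Roots of polynomials of degree at most $d$ are $1/d$-H\"older in the coefficients. Therefore there are real, $c\Gamma$-separated constants $\xi_i=o(1)$ with
\begin{equation}\label{par}
x_i(y)=\bar x(y)+\xi_i+O(\eta),\qquad \eta=e^{-cR\ell},
\end{equation}
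on this smaller annulus. For large $R$ we have $\eta\ll\Gamma$, so each $x_i$ is single valued and holomorphic there. Over $1\le|x|\le2$, the roots of $W$ thus form $d$ holomorphic branches, labeled by the pairs $(\alpha,i)$.

Now apply \eqref{plus} at the energy corresponding to $y=3a/2$. Since $e^{-cn}=o(r)$, the two-dimensional space it provides is within $o(1)$ of a subspace of the span of the eigenvectors belonging to the branches of slope $a$. So there are at least two such branches. By Lemma \ref{wron} on $[-2n,2n]$, their eigenvalues are not contained in an interval of length $e^{-Cn}$. Hence two consecutive ones, $y_j$ and $y_{j+1}$, differ by at least $e^{-C'n}$ at this point. Let $\zeta$ be the difference of their constants $\xi$. By \eqref{par},
\begin{equation}\label{pair}
y_{j+1}(x)=y_j(x+\zeta)+O(\eta)\ \text{ on }[1,2],\qquad e^{-Cn}\le\zeta=o(1).
\end{equation}

\medskip\noindent\textbf{Step 6: an approximate common factor.}
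We carry \eqref{pair} through the crossing by constructing an approximate common factor of $W(x,y)$ and $W(x+\zeta,y)$.

Let $K=6d^3$, and take $R$ so large that $\eta\le\Gamma^{K^{d^2+2}}$. This can be arranged in advance, because $d\le M_1+2$. There are at most $d^2$ numbers $|\xi_i+\zeta-\xi_{i'}|$ with $i,i'$ belonging to the same slope. So for some $\mu\in\{\Gamma^{K},\Gamma^{K^2},\dots,\Gamma^{K^{d^2+1}}\}$, each of them is either at most $\mu^K$ or at least $\mu$. Call a branch $(\alpha,i)$ \emph{matched} if the first alternative holds for some $i'$. Let $k$ be the number of matched branches. The branch that agrees with $y_{j+1}$ on $[1,2]$ is one of them.

For $|x|\le2$, let $g_1,\dots,g_d$ be the values of $W(x+\zeta,\cdot)$ at the roots of $W(x,\cdot)$. Their elementary symmetric functions are holomorphic in $x$. Over $1\le|x|\le2$, by \eqref{lines} and \eqref{par}, the value on the branch $(\alpha,i)$ is
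\[
\big(C_\alpha x^{d-p}+o(1)\big)\prod_{i'=1}^p\big(\xi_i+\zeta-\xi_{i'}+O(\eta)\big),\qquad C_\alpha\ne0.
\]
On a matched branch this is $O(\mu^K)$. On any other branch it has modulus at least $c\mu^d$ and winding number at most $d$.

By the maximum principle, the elementary symmetric functions of degree greater than $d-k$ are $O(\mu^K)$ on the whole disc. The one of degree $d-k$, which we call $B(x)$, has modulus at least $c\mu^{d^2}$ on the annulus and has at most $d^2$ zeros, all in $|x|<1$. Dividing by a Blaschke product, we see that
\[
|B(x)|\ge c\mu^{2d^2}
\]
outside the union $U$ of the discs of radius $\mu$ about its zeros.

For $x\notin U$, Rouch\'e's theorem applied to $\prod_i(z-g_i)$ shows that exactly $k$ of the $g_i$ lie in $|z|<\mu^{3d^2}$, and that none lies on the boundary circle. Let $F_0(x,y)$ be the monic factor of $W(x,\cdot)$ formed from the corresponding $k$ roots. Its coefficients are bounded and holomorphic outside $U$. Near $|x|=2$ its roots are the matched branches.

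Define $F(x,y)$ by replacing each coefficient of $F_0$ with its Cauchy integral over $|x|=2$. Then $F$ is monic in $y$, holomorphic for $|x|<2$, and real for real $x,y$. The boundary of $U$ has length $O(\mu)$, so the coefficients of $F-F_0$ are $O(\sqrt\mu)$ at distance at least $\sqrt\mu$ from $U$. Also
\begin{equation}\label{Flim}
F(x,y)\to\prod_{(\alpha,i)\text{ matched}}(y-\alpha x).
\end{equation}

Put $\nu=\mu^{1/(2d)}$, so that $\nu\ll\Gamma\ll\zeta$. Every real $x$ with $|x|\le7/4$ is within $C\sqrt\mu$ of a real point at distance at least $\sqrt\mu$ from $U$. Hence the roots of $F(x,\cdot)$ are within $O(\nu)$ of $k$ distinct numbers $y_i(x)$, and each is also within $O(\nu)$ of some $y_{i'}(x+\zeta)$. By \eqref{gap} and the reality of $F$, these roots are real and simple. By continuity, each root $f(x)$ has indices $i,i'$ independent of $x$ such that
\begin{equation}\label{follow}
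f(x)=y_i(x)+O(\nu)=y_{i'}(x+\zeta)+O(\nu),\qquad -7/4\le x\le7/4.
\end{equation}

\medskip\noindent\textbf{Step 7: the contradiction.}
We first show that all matched slopes are positive. This is our version of the order reversal argument of \cite{GJ}. Apply \eqref{follow} to the largest root of $F$ to get
\[
y_{i'}(x+\zeta)-y_{i'}(x)=y_i(x)-y_{i'}(x)+O(\nu).
\]
By \eqref{Flim}, this root follows the largest matched slope $\alpha_{\max}$ for $x>0$ and the smallest matched slope $\alpha_{\min}$ for $x<0$. So the left side is $(\alpha_{\max}+o(1))\zeta$ at $x=1$ and $(\alpha_{\min}+o(1))\zeta$ at $x=-1$. The function $y_i-y_{i'}$ does not change sign. Hence $\alpha_{\min}$ and $\alpha_{\max}$ have the same sign, and it is positive because $a$ is a matched slope.

Put $\alpha_0=\alpha_{\min}/2$. For large $n$, every root of $F(x,\cdot)$ satisfies
\[
\im y\ge\alpha_0\im x
\]
on the upper half of the circle $|x|=3/2$. This follows from \eqref{Flim} away from the real axis, and from Lemma \ref{hyp} near $\pm3/2$. On the diameter both sides vanish. By \eqref{sub} the inequality holds in the whole upper half disc. Therefore every root of $F$ satisfies $f'\ge\alpha_0$ on $(-3/2,3/2)$.

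By \eqref{pair}, one root $f$ satisfies \eqref{follow} with $i=j+1$ and $i'=j$. Thus
\begin{equation}\label{open}
y_{j+1}(x)-y_j(x)=f(x)-f(x-\zeta)+O(\nu)\ge e^{-Cn},\qquad -1\le x\le1.
\end{equation}
By \eqref{Flim}, both $y_j$ and $y_{j+1}$ are negative at $x=-1$ and positive at $x=1$.

In the rescaled variables the curve $\theta=\theta_-(E)$ is the graph of a continuous function $y_-(x)=bx+o(1)$, with $b<0$. By \eqref{minus}, for each $x\in[-1,1]$ some $y_i(x)$ is within $2e^{-cn^2}/r\le e^{-c'n^2}$ of $y_-(x)$. On the other hand, $y_-$ starts above $y_{j+1}$ and ends below $y_j$, so somewhere it equals their midpoint. By \eqref{open}, at that point its distance from every $y_i$ is at least $e^{-Cn}/2$. This is a contradiction for large $n$, and Proposition \ref{double} is proved. \qed

\begin{thebibliography}{99}

\bibitem{Av} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015).

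\bibitem{AS} J. Avron and B. Simon, Singular continuous spectrum for a class of almost periodic Jacobi matrices, Bull. Amer. Math. Soc. 6 (1982).

\bibitem{BG} J. Bourgain and M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000).

\bibitem{CSZ} H. Cao, Y. Shi and Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.

\bibitem{CGS} J. Chan, M. Goldstein and W. Schlag, On non-perturbative Anderson localization for $C^\alpha$ potentials generated by shifts and skew-shifts, arXiv:math/0607302.

\bibitem{DK} P. Duarte and S. Klein, Lyapunov Exponents of Linear Cocycles, Atlantis Press, 2016.

\bibitem{El} L. H. Eliasson, Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum, Acta Math. 179 (1997).

\bibitem{FV} Y. Forman and T. VandenBoom, Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions, Mem. Amer. Math. Soc. (2025).

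\bibitem{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990).

\bibitem{Fu} A. Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem{GJ} L. Ge and S. Jitomirskaya, Supercritical Anderson localization for Diophantine frequencies, arXiv:2612.25132.

\bibitem{GWYZ} L. Ge, Y. Wang, J. You and X. Zhao, Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles, arXiv:2102.05175.

\bibitem{GS1} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).

\bibitem{GS2} M. Goldstein and W. Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, Geom. Funct. Anal. 18 (2008).

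\bibitem{J} S. Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, Ann. of Math. 150 (1999).

\bibitem{JLS} S. Jitomirskaya, N. Levi and T. Stoiber, (Sharp arithmetic) localization beyond transversality, arXiv:2610.17139.

\bibitem{JM1} S. Jitomirskaya and R. Mavi, Continuity of the measure of the spectrum for quasiperiodic Schr\"odinger operators with rough potentials, Comm. Math. Phys. 325 (2014).

\bibitem{JM2} S. Jitomirskaya and R. Mavi, Dynamical bounds for quasiperiodic Schr\"odinger operators with rough potentials, Int. Math. Res. Not. (2017); arXiv:1412.0309.

\bibitem{JS} S. Jitomirskaya and B. Simon, Operators with singular continuous spectrum III. Almost periodic Schr\"odinger operators, Comm. Math. Phys. 165 (1994).

\bibitem{Kl} S. Klein, Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function, J. Funct. Anal. 218 (2005).

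\bibitem{Le} B. Ya. Levin, Lectures on Entire Functions, American Mathematical Society, 1996.

\bibitem{LWYZ} X. Li, Z. Wang, J. You and Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.

\bibitem{LTY} J. Liang, K. Tao and J. You, Discontinuity of Lyapunov exponent in spaces of quasiperiodic cocycles: smoothness vs arithmetic, arXiv:2510.24041.

\bibitem{Si} Ya. G. Sinai, Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential, J. Stat. Phys. 46 (1987).

\end{thebibliography}

\end{document}
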